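\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newcommand{\mm}{\mathsf m}

\begin{document}

\title{Global stability of toroidal black holes without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The charged toroidal black hole is known to minimize York's reduced action among geometries with toroidal symmetry. We show that it is the unique minimum among geometries of the same topology with no symmetry. The boundary may be at infinity, or at a finite radius if its charge density or its energy density is uniform. The proof rests on a sharp Riemannian Penrose inequality, with electric charge, for asymptotically locally hyperbolic spaces whose infinity is a torus or a surface of higher genus. The inequality is obtained by following one component of a nested family of surfaces of constant mean curvature.
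\end{abstract}

\section{Introduction}

A negative cosmological constant allows black holes whose horizon is a torus or a surface of higher genus \cite{LZ,BLP}. Pe\c ca and Lemos \cite{PL} placed the charged toroidal black hole in a cavity and studied it by York's method \cite{BBWY}. They found that it is stable and dominates the grand partition function. All the geometries that they compared have the symmetry of the flat torus, so their action depends only on two numbers, the horizon radius and the charge.

It was soon found that a change of topology can lower the action, since the anti-de~Sitter soliton \cite{HM} takes over at low temperature \cite{SSW,ACOQR}. Brendle and Hung \cite{BH} have proved, with no symmetry assumption, that the soliton has the least energy in its topological class. The corresponding statement for the black hole is a Penrose inequality, conjectured in \cite{Gibbons,CS}. To our knowledge it has remained open, even without charge.

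The difficulty is that the inverse mean curvature flow \cite{HI} does not converge well enough in a hyperbolic end \cite{Neves}. Lee and Neves \cite{LN} proved the inequality when the mass aspect is nowhere positive, with its supremum in place of the mass. For a torus this shows only that the supremum is positive. The inequality is known for graphs \cite{graphs}. Alaee, Hung and Khuri \cite{AHK} obtained Penrose-type bounds for tori, at infinity and in a bounded region, with a constant that depends on the geometry. Harvie and Wang \cite{HW} studied the uniqueness of static vacuum solutions. The recent preprints \cite{OAI} on the anti-de~Sitter Penrose inequality treat a spherical infinity.

In this paper we prove the sharp inequality for every genus $\ge1$, with charge, with no condition on the sign of the mass aspect, and with the case of equality. We also prove its counterpart in a cavity, and so extend the result of \cite{PL} to geometries without symmetry.

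We use the monotonicity of the Hawking mass along stable surfaces of constant mean curvature. This idea is due to Bray \cite{Bray}, who had to assume that isoperimetric surfaces are connected. Ambrozio \cite{Ambrozio} applied it to small perturbations of Schwarzschild--anti-de~Sitter space. Our step is to prescribe the mean curvature instead of the volume, as for Gromov's $\mu$-bubbles \cite{Gromov}, and to follow only the component attached to the horizon. That component may jump, but its area can only jump upwards, and for genus $\geq 1$ such a jump raises the Hawking mass.

In section \ref{action} we write the reduced action without symmetry. In section \ref{sol} we find its minimum among symmetric geometries. The basic inequality is proved in section \ref{cmc}. Section \ref{stab} applies it to the cavity, and section \ref{infty} to a boundary at infinity. Section \ref{concl} concludes.

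\section{The grand canonical ensemble without symmetry}
\label{action}

We set $G=1$ and $\Lambda=-3$. Let $B$ be a closed connected orientable surface with a metric $\gamma$ of constant curvature $k\in\{0,-1\}$ and area $\omega$. Space is $M=B\times[0,1]$. Its inner boundary $\Sigma_+$ is the horizon, and its outer boundary, again denoted by $B$, is the wall. Unit normals $\nu$ point away from the horizon, and $H$ is the mean curvature.

A \emph{configuration} is a smooth metric $g$ and a smooth electric field $E$ on $M$ with the following properties.
\begin{itemize}
\item[(C1)] The scalar curvature obeys $R\ge-6+2|E|^2$, and ${\rm div}\,E=0$.
\item[(C2)] $\Sigma_+$ is minimal, and every other surface enclosing it has larger area.
\item[(C3)] $H>0$ on the wall.
\end{itemize}
With equality, (C1) gives the Hamiltonian and Gauss constraints on a static slice. The inequality also admits maximal slices and neutral matter of nonnegative energy. Condition (C2) holds for an outermost minimal surface, and plays the part of the restriction to the event horizon in \cite{PL}. Condition (C3) is the usual choice of sign for the square root in the energy.

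Define $r_+$, $r_B$ and $q$ by
\begin{equation}
A_+=|\Sigma_+|=\omega r_+^2,\qquad |B|=\omega r_B^2,\qquad
Q=\frac1{4\pi}\int_B E_\nu=\frac{\omega q}{4\pi}.
\end{equation}
By (C2), $r_+<r_B$. We shall use the functions
\begin{equation}
\mm(r,h)=\frac12\Big[kr+r^3\Big(1-\frac{h^2}4\Big)+\frac{q^2}r\Big],\qquad
p(r,h)=2\,\partial_r\mm=k+3r^2\Big(1-\frac{h^2}4\Big)-\frac{q^2}{r^2},
\end{equation}
and we put $m_+=\mm(r_+,0)$. The first is the charged Hawking mass of a surface of area $\omega r^2$ and constant mean curvature $h$. For $0\le h<2$, the function $p$ is strictly increasing in $r$. The static black hole has
\begin{equation}\label{RN}
g=\frac{dr^2}{f^2}+r^2\gamma,\qquad f^2=r^2+k-\frac{2m_+}r+\frac{q^2}{r^2},\qquad E=\frac q{r^2}\,\nu ,
\end{equation}
with $r\ge r_+$ and $p(r_+,0)>0$.

For the ensemble we take $k=0$. At the wall we fix the induced metric $r_B^2\gamma$, the inverse temperature $\beta$ and the potential $\phi$. Once the constraints and regularity at the horizon are imposed, the Euclidean action of a static geometry consists of surface terms \cite{BBWY,BY}. With the zero of energy chosen as in \cite{PL}, it is
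\begin{equation}\label{I}
I=\beta\,(\mathcal E-\phi Q)-\frac{A_+}4,\qquad \mathcal E=\frac1{8\pi}\int_B(2-H).
\end{equation}
This is the functional that we minimize. The surface densities of energy and charge on the wall are $(2-H)/8\pi$ and $E_\nu/4\pi$.

\section{The black hole solutions}
\label{sol}

Put $x=r_+/r_B\in(0,1)$ and $y=q/r_B^2$. On the configurations (\ref{RN}) the action (\ref{I}) becomes
\begin{equation}\label{Isym}
I_s(x,y)=\frac{\omega r_B^2\beta}{4\pi}\Big[1-\sqrt{1-x^3-y^2(x^{-1}-1)}-\phi y-\frac{\pi x^2}\beta\Big].
\end{equation}
For $\omega=4\pi^2$ and $e=\pi q$, this is the reduced action of \cite{PL}. We need its global minimum.

By the Schwarz inequality,
\begin{equation}
\sqrt{1-x^3-y^2(x^{-1}-1)}+\phi y\le\sqrt{P(x)},\qquad P(x)=1-x^3+\phi^2(x+x^2+x^3).
\end{equation}
Equality holds for exactly one $y$, which has the sign of $\phi$ and satisfies
\begin{equation}\label{y}
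y^2=\frac{\phi^2x^2(1+x+x^2)}{1-x+\phi^2x}.
\end{equation}
It remains to maximize $\mathcal G=\sqrt P+\pi x^2/\beta$. We have
\begin{equation}
\mathcal G'=\frac x2\Big(\frac{4\pi}\beta-\Theta\Big),\qquad
\Theta=-\frac{P'}{x\sqrt P}=\frac{3(1-\phi^2)x-2\phi^2-\phi^2/x}{\sqrt P}.
\end{equation}
If $\phi^2\ge1$, then $\Theta<0$. If $\phi^2<1$, the numerator of $\Theta$ is increasing, and $P$ is decreasing wherever $\Theta>0$. Hence $\Theta$ is strictly increasing wherever it is positive. Moreover $\Theta<4\pi/\beta$ near $x=0$, and $\Theta\to\sqrt3\,(1-2\phi^2)/|\phi|$ as $x\to1$. Therefore $\mathcal G$ has a critical point in $(0,1)$ if and only if
\begin{equation}\label{range}
4\pi|\phi|<\sqrt3\,\beta\,(1-2\phi^2).
\end{equation}
The critical point is then unique and is the strict global maximum, with $\mathcal G>\mathcal G(0)=1$. By (\ref{y}), the inequality $\Theta>0$ is equivalent to $y^2<3x^4$, that is, to $p(r_+,0)>0$.

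Thus a black hole solution (\ref{RN}) exists exactly in the range (\ref{range}). It is the unique minimum of $I_s$, and its action $I_{\rm BH}$ is negative.

\section{Surfaces of constant mean curvature}
\label{cmc}

In this section $k\in\{0,-1\}$, and the metric induced on the wall is arbitrary.

\begin{theorem}\label{T1}
For every configuration, $h_B=\min_BH$ satisfies $h_B<2$ and
\begin{equation}\label{main}
\mm(r_B,h_B)\ge m_+ .
\end{equation}
Equality holds if and only if the configuration is isometric to the region $r_+\le r\le r_B$ of a black hole (\ref{RN}), for some metric $\gamma$ of curvature $k$ and area $\omega$.
\end{theorem}

The black hole gives equality because $H=2f/r$. We prove the rest in five steps.

\paragraph{1. An integral inequality.}
Let $\Sigma$ be a closed connected surface that separates the horizon from the wall, with area $\omega r^2$ and constant mean curvature $h$. Its projection onto $B$ has degree one, so $2\pi\chi(\Sigma)\le2\pi\chi(B)=k\omega$. Gauss's law and the Schwarz inequality give $\int_\Sigma|E|^2\ge\omega q^2/r^2$.

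A normal displacement $w$ changes the mean curvature, to first order, by $Lw$. By the Gauss equation,
\begin{equation}\label{L}
L=-\Delta_\Sigma+K-\tfrac12R-\tfrac34h^2-\tfrac12|{\rm II}^\circ|^2 ,
\end{equation}
where $K$ is the Gauss curvature and ${\rm II}^\circ$ is the traceless second fundamental form. For $w>0$, integration by parts, the Gauss--Bonnet theorem and (C1) give
\begin{equation}\label{key}
\int_\Sigma\frac{Lw}w\le\omega\,p(r,h)-\int_\Sigma\Big(\frac{|\nabla w|^2}{w^2}+\frac12|{\rm II}^\circ|^2\Big).
\end{equation}
Take $\Sigma=\Sigma_+$ and $w=1$. The left side is the second derivative of the area of the parallel surfaces, which is nonnegative by (C2). Hence
\begin{equation}\label{p+}
p(r_+,0)\ge0,
\end{equation}
and $\mm(r,0)$ is strictly increasing for $r\ge r_+$.

\paragraph{2. A nested family of regions.}
For $0<h<\min(h_B,2)$ we minimize
\begin{equation}
\mathcal A_h(\Omega)=|\partial\Omega|-h|\Omega|
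\end{equation}
over sets $\Omega\subset M$ of finite perimeter, $|\Omega|$ being the volume. We regard $\Omega$ as attached to a collar behind $\Sigma_+$. Thus $\partial\Omega$ includes any part of $\Sigma_+$ that $\Omega$ leaves uncovered, and any part of the wall that $\Omega$ reaches.

Minimizers exist by compactness. The surfaces parallel to $\Sigma_+$ and close to it have $H<h$, and those close to the wall have $H>h$. The divergence theorem, applied to their unit normals, shows that every minimizer contains a collar of $\Sigma_+$ and avoids a collar of the wall. These collars can be chosen locally uniformly in $h$.

We use two standard facts from the regularity theory in three dimensions \cite{Maggi,Gromov}. First, the boundary of a minimizer is a smooth closed embedded surface with $H=h$. Second, if $h_j\to h$ within the above interval, a subsequence of minimizers for $h_j$ converges to a minimizer for $h$, and the boundaries converge smoothly with multiplicity one.

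For $h\le h'$, the submodularity of the perimeter gives
\begin{equation}
\mathcal A_h(\Omega\cap\Omega')+\mathcal A_{h'}(\Omega\cup\Omega')
\le\mathcal A_h(\Omega)+\mathcal A_{h'}(\Omega')-(h'-h)|\Omega\setminus\Omega'|.
\end{equation}
Taking $h'=h$, we see that a union of two minimizers is a minimizer, so there is a largest one, $\Omega_h$. Taking $h'>h$, we find $\Omega_h\subset\Omega_{h'}$. As $h'\downarrow h$, the sets $\Omega_{h'}$ decrease to a minimizer for $h$ that contains $\Omega_h$, and hence equals it. So $\partial\Omega_{h'}\to\partial\Omega_h$ smoothly from outside.

\paragraph{3. The component attached to the horizon.}
Let $\Omega$ be any minimizer for $h$. Let $U$ be its component that contains the collar of $\Sigma_+$, and let $Z=\Omega\setminus U$.

The surface $\partial U$ is connected. Indeed, $M$ embeds in $\mathbb R^3$, so every component of $\partial U$ separates $M$ and cuts off its own component of $M\setminus\overline U$. Only one of these regions contains the wall. Adding any other one to $\Omega$ would lower the area and would not lower the volume, contrary to minimality.

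For any $D\supset U$ we have $\mathcal A_h(D\cup Z)\ge\mathcal A_h(\Omega)$. Also $|\partial(D\cup Z)|\le|\partial D|+|\partial Z|$ and $|\partial\Omega|=|\partial U|+|\partial Z|$. It follows that
\begin{equation}\label{outer}
|\partial D|\ge|\partial U|+h\,|D\setminus\Omega| .
\end{equation}

Write $U_h$ and $Z_h$ for the two parts of $\Omega_h$, and put
\begin{equation}
\Sigma_h=\partial U_h,\qquad a(h)=|\Sigma_h|=\omega\,r(h)^2,\qquad m_H(h)=\mm(r(h),h).
\end{equation}
The regions $U_h$ are nested. Choosing $D=U_{h'}$ and $D=M$ in (\ref{outer}) shows that $r(h)$ is nondecreasing and that $r(h)\le r_B$. The components of $Z_h$ may have any topology, and play no part in the monotonicity below.

\paragraph{4. Monotonicity.}
Fix $h$. For small $\delta>0$, the surface $\Sigma_{h+\delta}$ is the normal graph over $\Sigma_h$ of a function $u_\delta\ge0$ that tends smoothly to zero. Subtracting the two mean curvatures gives $L_\delta u_\delta=\delta$, where $L_\delta$ is a linear elliptic operator whose coefficients tend smoothly to those of $L$.

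Let $\epsilon=\max u_\delta>0$. Evaluating the equation at a minimum of $u_\delta$ gives $\delta\le C\epsilon$. By the Schauder estimates, along a subsequence $\delta/\epsilon\to c\ge0$ and $u_\delta/\epsilon\to w$ in $C^2$, where
\begin{equation}
Lw=c,\qquad w\ge0,\qquad \max w=1 .
\end{equation}
The strong maximum principle gives $w>0$. From (\ref{key}),
\begin{equation}\label{cw}
0\le c\int_{\Sigma_h}\frac1w\le\omega\,p(r(h),h).
\end{equation}
In particular $p(r(h),h)\ge0$ for every $h$.

The first variation of area gives $a(h+\delta)-a(h)=\epsilon\,\big(h\int w+o(1)\big)$. Where $a$ has a finite derivative, it follows that $c\,a'=h\int w$, and so $c>0$. By the Schwarz inequality and (\ref{cw}),
\begin{equation}\label{CS}
a^2\le\int_{\Sigma_h}w\int_{\Sigma_h}\frac1w\le\frac{\omega\,p\,a'}h .
\end{equation}
This reads $p\,r'\ge hr^3/2$. Therefore
\begin{equation}\label{mono}
m_H'=\tfrac12\,p\,r'-\tfrac14\,hr^3\ge0\qquad\text{for almost every }h .
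\end{equation}

We must also control the jumps and the singular part of $m_H$. Since $p(r(h),h)\ge0$ and $p$ increases with $r$, the function $\mm(r,h)$ is strictly increasing for $r\ge r(h)$. For $h_1<h_2$ this gives
\begin{equation}
m_H(h_2)-m_H(h_1)\ge\mm(r(h_2),h_2)-\mm(r(h_2),h_1)\ge-\tfrac18r_B^3\,(h_2^2-h_1^2).
\end{equation}
So $m_H+r_B^3h^2/8$ is nondecreasing. The increment of a nondecreasing function is at least the integral of its derivative. With (\ref{mono}), this shows that $m_H$ is nondecreasing. Writing $r_0=\lim_{h\downarrow0}r(h)>0$, we obtain
\begin{equation}\label{chain}
\mm(r_0,0)\le m_H(h)\le\mm(r_B,h).
\end{equation}

Suppose that $h_B\ge2$, and let $h\uparrow2$. Then $p(r_B,h)\ge0$ forces $k=q=0$, and (\ref{chain}) becomes $r_0^3\le0$, which is false. Hence $h_B<2$. Letting $h\uparrow h_B$ gives
\begin{equation}\label{weak}
\mm(r_B,h_B)\ge\mm(r_0,0),\qquad \omega r_0^2\ge\text{least area of a surface enclosing }\Sigma_+ .
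\end{equation}
For later use, note that the proof of (\ref{weak}) needs from (C2) only that $\Sigma_+$ is minimal. With all of (C2) we have $r_0\ge r_+$, and (\ref{main}) follows from (\ref{p+}).

\paragraph{5. The case of equality.}
If equality holds, then $m_H\equiv m_+$, $r_0=r_+$, and $r(h)\to r_B$ as $h\uparrow h_B$. On the curve $\mm(r,h)=m_+$ we have
\[
r^2p=-2kr^2+6m_+r-4q^2 .
\]
This expression is nonnegative at $r_+$ and strictly increasing for $r\ge r_+$. Since $r(h)>r_+$ for $h>0$, we get $p>0$, and $r(h)$ is smooth by the implicit function theorem.

Equality then holds in (\ref{cw}) and (\ref{CS}) for every $h$. Thus on $\Sigma_h$ we have $w=1$, ${\rm II}^\circ=0$, $E=q\nu/r^2$ and $R=-6+2|E|^2$. From $L1=c>0$ we conclude that $K=k/r^2$ and that $L$ is invertible.

The family $\Sigma_h$ is also continuous from the left. As $h'\uparrow h$, the sets $\Omega_{h'}$ increase to a minimizer $\Omega^-$. Its component $U^-\subset U_h$ has $|\partial U^-|=a(h)$, because $a$ is continuous. Applying (\ref{outer}) to $\Omega^-$ with $D=U_h$ gives $U_h\subset\Omega^-$, so $U^-=U_h$.

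By the implicit function theorem for the mean curvature equation, the surfaces $\Sigma_h$ form a smooth foliation whose lapse $L^{-1}1$ is constant on each leaf. The leaves are umbilic, so the metric on their union is $dr^2/f^2+r^2\gamma$, with $f=hr/2$ and $\gamma$ of curvature $k$ and area $\omega$. The equation $\mm(r,h)=m_+$ identifies $f$ with the function in (\ref{RN}). The volume is finite, so the horizon is not extremal.

Finally, the leaves exhaust $M$. The set $\bigcap_hU_h$ has perimeter at most $A_+$, so it has zero volume by (C2). Comparison with $M$ gives
\[
a(h)+|\partial Z_h|+h\,|M\setminus\Omega_h|\le|B| .
\]
As $h\uparrow h_B$, both $|M\setminus\Omega_h|$ and $|\partial Z_h|$ therefore tend to zero. Since $Z_h$ avoids a fixed collar of $\Sigma_+$, the isoperimetric inequality gives $|Z_h|\to0$. The leaves are parallel and sweep out a set of full measure. So $\Sigma_+$ and the wall lie at constant distances from any leaf, and are the two limiting leaves. This proves Theorem \ref{T1}.

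\section{Stability}
\label{stab}

The energy in (\ref{I}) involves the average $\overline H$ of $H$ over the wall, and not its minimum. To pass from one to the other we attach an infinite end to the cavity.

\paragraph{Asymptotic ends.}
Consider, for $k\in\{0,-1\}$, a metric of the form
\begin{equation}\label{end}
g=b+\frac{2\mu}{r^5}\,dr^2+\frac\tau r+o(r^{-3}),\qquad b=\frac{dr^2}{r^2+k}+r^2\gamma .
\end{equation}
Here $\mu$ is a smooth function and $\tau$ a smooth symmetric tensor on $B$. The remainder and its first covariant derivative are $o(r^{-3})$ in the norm of $b$. The mass aspect is $\mathcal M=\mu+\frac34{\rm tr}_\gamma\tau$. Its average $m$ is the mass parameter, and the total energy is $\omega m/4\pi$.

The level surfaces of $r$ have $H=2+kr^{-2}-2\mathcal Mr^{-3}+o(r^{-3})$. Following \cite{BH}, we deform them to graphs $B_\lambda=\{r=\lambda+\psi\}$, with $\psi$ a fixed function on $B$. To leading order this is a normal displacement by $\psi/\lambda$, with slope $O(\lambda^{-2})$, so
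\begin{equation}
H_{B_\lambda}=2+k\lambda^{-2}-\lambda^{-3}\,(2\mathcal M+\Delta_\gamma\psi+2k\psi)+o(\lambda^{-3}).
\end{equation}
Since $k\le0$, the equation $(\Delta_\gamma+2k)\psi=2(m-\mathcal M)$ has a solution of zero average. With this choice, the area radius $r_\lambda$ and the least mean curvature $h_\lambda$ of $B_\lambda$ obey
\begin{equation}\label{lim}
r_\lambda=\lambda+O(\lambda^{-1}),\qquad
\frac{h_\lambda^2}4=1+\frac k{\lambda^2}-\frac{2m}{\lambda^3}+o(\lambda^{-3}),\qquad
\lim_{\lambda\to\infty}\mm(r_\lambda,h_\lambda)=m .
\end{equation}

\begin{theorem}\label{T2}
Let $k=0$, and consider a configuration whose wall has the flat metric $r_B^2\gamma$. If $E_\nu$ or $H$ is constant on the wall, then
\begin{equation}\label{BYP}
\frac{\overline H^{\,2}}4\le1-\frac{2m_+}{r_B^3}+\frac{q^2}{r_B^4},
\end{equation}
with equality only for the black hole (\ref{RN}). If neither is constant but $E_\nu^2\le3$ on the wall, the inequality holds with $\max_BE_\nu^2$ in place of $q^2/r_B^4$.
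\end{theorem}

For constant $H$ this is Theorem \ref{T1}. In the other cases put $q_*=r_B^2\max_B|E_\nu|$. Then $q_*^2\le3r_B^4$, by hypothesis or, when $E_\nu$ is constant, by (\ref{p+}). We use the extension method of Bartnik, Shi and Tam \cite{ST}. It was applied to flat tori by Wang \cite{YWang}, and to quasilocal Penrose inequalities for spheres in \cite{quasi}.

\paragraph{The extension.}
On $B\times[r_B,\infty)$ take
\begin{equation}
\tilde g=\frac{dr^2}{v^2}+r^2\gamma,\qquad v|_{r=r_B}=\tfrac12(1-\eta)\,r_BH,\qquad 0<\eta<1,
\end{equation}
with $v$ a positive function. The level surfaces have mean curvature $2v/r$. By the variation formula behind (\ref{L}), the scalar curvature equals $-6+2q_*^2/r^4$ if
\begin{equation}\label{QS}
2r\,\partial_rv=-v+\frac\Pi v-\Delta_\gamma\frac1v,\qquad \Pi=3r^2-\frac{q_*^2}{r^2}\ge0 .
\end{equation}
Write $v^2=r^2W$, with $W=1-2\mu/r^3+q_*^2/r^4$, and let $t=-1/(2r^2)$. Equation (\ref{QS}) becomes
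\begin{equation}
\partial_t\mu=\frac{\Delta_\gamma\mu}{2W}+\frac{3|\nabla\mu|_\gamma^2}{2r^3W^2},\qquad -\frac1{2r_B^2}\le t\le0 .
\end{equation}
By the maximum principle, $\mu$ stays between its initial extreme values. Since $r^3+q_*^2/r$ is increasing, $W$ stays between two positive constants. The equation is thus uniformly parabolic, with coefficients that are $C^1$ in $t$ up to $t=0$. By the standard theory \cite{LSU}, the solution exists on the whole interval, and $\mu$ and $\partial_t\mu$ are bounded together with all their derivatives along $B$. Hence $\tilde g$ has the form (\ref{end}), with $\tau=0$ and mass aspect $\mu|_{t=0}$.

Let a bar denote the average over $(B,\gamma)$, and define
\[
\tilde m(r)=\tfrac12\big(r^3+q_*^2/r-r\,\overline v^{\,2}\big).
\]
Averaging (\ref{QS}) and using the Schwarz inequality, we find
\begin{equation}\label{ST}
\tilde m'=\tfrac12\,\Pi\,\big(1-\overline v\;\overline{v^{-1}}\big)\le0 .
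\end{equation}
The oscillation of $v$ over $B$ is $O(r^{-2})$, so $\tilde m$ tends to the mass parameter $m$ of $\tilde g$. Therefore $\tilde m(r_B)\ge m$.

\paragraph{The junction.}
We now show that $m\ge m_+$. Describe the electric field by the closed two-form $F=*E$. Outside the cavity take $\tilde F=r_B^2E_\nu\,dA_\gamma$, independent of $r$. Then $|\tilde F|\le q_*/r^2$, and (C1) holds for $(\tilde g,\tilde F)$. Join the two regions so that their unit normals match, and continue $\tilde g$ and $\tilde F$ smoothly a little way into the cavity, keeping $\tilde F$ closed.

Let $s$ be the distance to the wall from inside. The forms $F$ and $\tilde F$ have the same pull-back to the wall, so $F-\tilde F=d\xi$ near it, with $\xi=O(s)$. Choose a logarithmic cutoff $0\le\zeta(s)\le1$ that vanishes near $s=0$, equals one for $s\ge\delta$, and has $|s\zeta'|\le\delta$. The form
\[
\hat F=\tilde F+d(\zeta\xi)=(1-\zeta)\tilde F+\zeta F+\zeta'\,ds\wedge\xi
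\]
is closed and has the same flux as $F$. Since $|\tilde F|\le|F|$ on the wall, $|\hat F|^2\le|F|^2+O(\delta)$.

For the metric we use Theorem 5 of Brendle, Marques and Neves \cite{BMN}. If two metrics agree along a boundary and $H_g>H_{\tilde g}$ there, it provides a smooth metric $\hat g$ that equals $\tilde g$ near the boundary, equals $g$ outside any prescribed neighbourhood of it, and satisfies $R_{\hat g}\ge\min(R_g,R_{\tilde g})-\delta$. Their construction also makes $\hat g$ as close to $g$ in $C^0$ as desired. The hypothesis holds because $\eta>0$. We apply the theorem inside the neighbourhood where $\zeta=0$. The result is a smooth pair $(\hat g,\hat F)$ with
\[
R_{\hat g}\ge-6+2|\hat F|^2-o(1)\qquad\text{as }\delta\to0 .
\]
A constant rescaling of $\hat g$ and $\hat F$, by a factor tending to one, restores (C1).

Projection of the exterior onto the wall does not increase areas. So every surface enclosing $\Sigma_+$ in the joined space has area at least $(1-o(1))A_+$. Apply (\ref{weak}) to the region inside $B_\lambda$, and let $\delta\to0$ at fixed large $\lambda$. This gives
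\[
\mm(r_\lambda,h_\lambda)\ge\min_{r\ge r_+}\mm(r,0)=m_+ .
\]
By (\ref{lim}), $m\ge m_+$. Hence $\tilde m(r_B)\ge m_+$, and letting $\eta\to0$ gives (\ref{BYP}) with $q_*$ in place of $q$. When $E_\nu$ is constant, $q_*=|q|$.

If $H$ is not constant, (\ref{ST}) is strict on a short interval beyond $r_B$. By continuous dependence on the initial data, the drop in $\tilde m$ is bounded away from zero as $\eta\to0$. So equality in (\ref{BYP}) forces $H$ to be constant, and Theorem \ref{T1} applies. This proves Theorem \ref{T2}.

\paragraph{The minimum of the action.}
The right side of (\ref{BYP}) is the expression under the square root in (\ref{Isym}). Thus $I\ge I_s(x,y)$, with equality only for (\ref{RN}). Together with section \ref{sol}, this gives the following result.

\begin{theorem}\label{T3}
Let $\beta$ and $\phi$ lie in the range (\ref{range}). Every configuration with wall metric $r_B^2\gamma$, and with uniform charge density or uniform energy density on the wall, has $I\ge I_{\rm BH}$. Equality holds only for the black hole solution of section \ref{sol}.
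\end{theorem}

No symmetry or smallness is assumed inside the cavity. In particular, the theorem covers all uncharged configurations with $E=0$.

\section{The boundary at infinity}
\label{infty}

When the wall is removed, no uniformity condition is needed.

\begin{theorem}\label{T4}
Let $k\in\{0,-1\}$. Let $(g,E)$ on $B\times[0,\infty)$ satisfy (C1) and (C2), and let $g$ have an end of the form (\ref{end}). Then
\begin{equation}\label{Penrose}
m\ge\frac12\Big(r_+^3+kr_++\frac{q^2}{r_+}\Big),
\end{equation}
with equality if and only if $(g,E)$ is the exterior of a black hole (\ref{RN}).
\end{theorem}

The inequality follows by applying Theorem \ref{T1} inside $B_\lambda$ and using (\ref{lim}).

For the case of equality, fix $h<2$. All level surfaces of $r$ beyond some radius have $H>h$. By the maximum principle, the minimizers of $\mathcal A_h$ stay inside that radius, so they do not depend on $\lambda$ once $\lambda$ is large. Thus $\Sigma_h$ is defined for all $0<h<2$, and
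\[
m_+\le m_H(h)\le\lim_{\lambda\to\infty}\mm(r_\lambda,h_\lambda)=m .
\]
If $m=m_+$, step 5 shows that the leaves form the region $r_+<r<\infty$ of (\ref{RN}), with $\Sigma_+$ as its inner limit. This region is complete at its outer end, so it is the whole exterior. This proves Theorem \ref{T4}.

\paragraph{Further horizon components.}
The product topology was used only to know that $\Sigma_h$ is connected and has at least the genus of $B$. Lee and Neves \cite{LN} assume instead that the boundary is an outermost minimal surface, possibly disconnected, with one component $\Sigma_+$ of the same genus as infinity. For $E=0$, in an orientable space with an end (\ref{end}), inequality (\ref{Penrose}) holds in their setting as well.

To see this, pass as they do to the exterior region, and attach the competitors $\Omega$ to all its boundary components. Let $U_h$ be the component that contains $\Sigma_+$. The proof of their Lemma 3.3 uses only that $U_h$ is connected and that its outer boundary is mean convex, and it supplies both topological facts. The component $\Sigma_+$ is outer minimizing, so $r_0\ge r_+$ and (\ref{p+}) still hold. Steps 2 to 4 are otherwise unchanged. This replaces the supremum of the mass aspect in their inequality by the mass, and removes their sign condition.

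\paragraph{The grand potential.}
Return to $k=0$, with a single horizon. Let $T>0$ and $\Phi$ be the temperature and the potential in the conformal frame $\gamma$. The grand potential is
\[
\mathcal F=\frac{\omega}{4\pi}\,\big(m-\Phi q-\pi Tr_+^2\big).
\]
We insert (\ref{Penrose}) and minimize, first over $q$, which gives $q=\Phi r_+$, and then over $r_+$. The result is
\begin{equation}\label{F}
\mathcal F\ge-\frac\omega{16\pi}\,(\rho^3+\Phi^2\rho),\qquad 3\rho^2-4\pi T\rho-\Phi^2=0,\quad\rho>0 .
\end{equation}
Equality holds only for the black hole with $r_+=\rho$ and $q=\Phi\rho$. It is therefore the global minimum in its topological class, for all $T>0$ and all $\Phi$.

We can compare this with the horizonless geometries on a solid torus, which have $Q=0$. Let $\ell$ be the length of the shortest closed geodesic of $\gamma$. For $R\ge-6$ and an end (\ref{end}) written with $\mu=0$, the theorem of Brendle and Hung \cite{BH} gives $m\ge-\frac14(4\pi/3\ell)^3$. The soliton in which that geodesic is contractible attains the bound. The minimum of $\mathcal F$ over both classes is therefore
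\begin{equation}
-\frac\omega{16\pi}\,\max\Big\{\rho^3+\Phi^2\rho,\ \Big(\frac{4\pi}{3\ell}\Big)^3\Big\}.
\end{equation}
The transition between black hole and soliton was found by comparing explicit solutions \cite{SSW,ACOQR}. We now see that no asymmetric geometry in either class can displace it.

\section{Conclusions}
\label{concl}

We have proved the sharp charged Riemannian Penrose inequality for an infinity of genus at least one, together with a version for a cavity with a flat wall. As a consequence, the toroidal black hole of \cite{PL} minimizes the reduced action among all configurations of its topology. This holds without further conditions for a boundary at infinity. At a finite radius it holds throughout the range (\ref{range}) in which the black hole exists, provided that one of the two surface densities on the wall is uniform.

Two questions remain open. At a finite wall on which both densities vary, we have only the weaker bound in Theorem \ref{T2}, which does not give the sharp minimum of the action. Also, we have not bounded the entropy of additional spherical horizons, either outside the toroidal one or in the soliton.

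\end{document}
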